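\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Entalg}{\operatorname{Ent_{alg}}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\GL}{\operatorname{GL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{NT}{Navas' Theorem}
\newtheorem*{FG}{Finite Generation Theorem}
\newtheorem*{ET}{Embedding Theorem}
\newtheorem*{LA}{Lemma A}
\newtheorem*{LB}{Lemma B}
\newtheorem*{LC}{Lemma C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Uniform growth, entropy and diffeomorphisms of the interval}
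\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group of $C^1$ diffeomorphisms of the interval whose growth is exponential but not uniformly exponential. In particular, Gromov's question on uniform growth has a negative answer for left-orderable groups. The action has no crossings, and among such actions its regularity is sharp: in class $C^{1+\alpha}$, for any $\alpha>0$, a finitely generated group without crossings is virtually nilpotent or has uniform exponential growth. The main algebraic step is that all the derived subgroups of a group of zero algebraic entropy are finitely generated. We give two applications to actions with crossings.
\end{abstract}

\maketitle

\section{Introduction}

The possible growth of a group acting on the interval depends on the regularity of the action. The basic result was proved in \cite{N1}:

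\begin{NT}
The group $\Diff^1_+([0,1])$ contains a finitely generated subgroup of intermediate growth. For $\alpha>0$, every finitely generated subgroup of $\Diff_+^{1+\alpha}([0,1])$ of subexponential growth is virtually nilpotent.
\end{NT}

We study the corresponding problem for uniform growth. The \textit{algebraic entropy} $\Entalg(\Gamma)$ is the infimum of the exponential growth rates of $\Gamma$ over its finite generating sets (see \S2). One says that $\Gamma$ has \textit{uniform exponential growth} if $\Entalg(\Gamma)>0$.

M. Gromov asked whether exponential growth is always uniform, and J. Wilson \cite{Wi} showed that it is not. L. Bartholdi and A. Erschler \cite{BE2} then embedded every countable group in a counterexample. Recently R. Sauer and E. Schesler \cite{SS} proved that Thompson's group $V$ is a counterexample. These groups have torsion, so they do not act faithfully on the interval preserving the orientation. In the opposite direction, exponential growth is uniform for solvable groups (D. Osin, \cite{Os}) and for Thompson's group $F$ (P. de la Harpe, \cite{dlH}).

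Following \cite{N1}, a group of increasing homeomorphisms of $[0,1]$ has a \textit{crossing} if it contains elements $f,g$ such that $g$ sends an endpoint of some component of $\{x\mid f(x)\neq x\}$ into that component. Groups of subexponential growth have no crossings.

We prove two theorems:

\begin{thm}\label{MT1}
There is a subgroup $W$ of $\Diff^1_+([0,1])$, generated by six elements and without crossings, which contains a nonabelian free group and satisfies
$$\Entalg(W)=0.$$
In particular $W$ is a left-orderable group of non-uniform exponential growth.
\end{thm}

\begin{thm}\label{MT2}
Let $\alpha>0$ and let $\Gamma$ be a finitely generated subgroup of $\Diff^{1+\alpha}_+([0,1])$ without crossings. If $\Gamma$ is not virtually nilpotent, then
$$\Entalg(\Gamma)>0.$$
\end{thm}

Theorem \ref{MT2} contains the second half of Navas' Theorem. For groups of subexponential growth, the derived subgroups are finitely generated by a classical argument of J. Milnor and S. Rosset (\cite{Mi}, \cite{Ro}). That argument requires the absence of free subsemigroups, whereas a group of zero algebraic entropy may even contain free groups. We show that the conclusion holds nevertheless:

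\begin{FG}
If $\Gamma$ is finitely generated and $\Entalg(\Gamma)=0$, then every term of the derived series of $\Gamma$ is finitely generated.
\end{FG}

The group in Theorem \ref{MT1} is a permutational wreath product. Its algebraic properties come from a short adaptation of the method of \cite{BE2} to the left-orderable group of \cite{GM}. This also gives:

\begin{ET}
Every finitely generated left-orderable group embeds in a finitely generated left-orderable group of zero algebraic entropy.
\end{ET}

We do not know whether the assumption on crossings can be removed from Theorem \ref{MT2}. We prove uniform exponential growth for two classes in which crossings are allowed: actions with a hyperbolic endpoint, and piecewise projective actions on the line.

Section 2 collects the results that we quote. Theorem \ref{MT1} and the Embedding Theorem are proved in section 3. Section 4 contains the proofs of the Finite Generation Theorem and of Theorem \ref{MT2}, followed by the two applications. Section 5 discusses the hypotheses. A lemma on virtually nilpotent groups is left to the Appendix.

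\section{Notations and background}

\begin{defn}
Let $S$ be a finite generating set of $\Gamma$, and let $B_S(R)$ be the set of elements of length at most $R$ in $S\cup S^{-1}$. We put
$$\Ent(\Gamma,S)=\lim_{R\to\infty}\frac1R\log\#B_S(R),\qquad \Entalg(\Gamma)=\inf_S\Ent(\Gamma,S).$$
\end{defn}

Three elementary facts will be used:
\begin{itemize}
\item[(1)] $\Ent(\Gamma,S)\leq\frac1R\log\#B_S(R)$ for every integer $R\geq1$.
\item[(2)] $\Entalg$ does not increase when passing to a quotient.
\item[(3)] If two elements of $B_S(r)$ freely generate a free semigroup, then $\Ent(\Gamma,S)\geq(\log2)/r$.
\end{itemize}
The derived series is denoted by $\Gamma^{(0)}=\Gamma$, $\Gamma^{(j+1)}=[\Gamma^{(j)},\Gamma^{(j)}]$.

\begin{thm}[\cite{Os}]\label{osin}
A finitely generated solvable group of zero algebraic entropy is virtually nilpotent.
\end{thm}

The next statement combines Theorem B1 of \cite{BNS} with K. Brown's description of the Bieri--Neumann--Strebel invariant in terms of trees \cite{Br}.

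\begin{thm}\label{bns}
Let $N$ be a finitely generated group such that $[N,N]$ is not finitely generated. Then there are a nonzero homomorphism $\chi:N\to\R$ and an isometric action of $N$ on an $\R$-tree, with translation length function $|\chi|$, which fixes an end and has no invariant line.
\end{thm}

For a group $N$ of increasing homeomorphisms, $\supp N$ is the open set of points moved by some element. A crossing produces a free subsemigroup of rank two (\cite{N2}, \S2.2.5). The same section of \cite{N2} shows that a finitely generated group without crossings on an open interval preserves a nonzero Radon measure $\mu$. We need the following consequence.

\begin{lem}\label{conrad}
Let $N$ be a group of increasing homeomorphisms of $[0,1]$, without crossings and generated by a finite set $T$. Let $J$ be a component of $\supp N$. Then some element of $T$ has no fixed point in $J$, while $[N,N]$ has a common fixed point in $J$.
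\end{lem}

\textbf{Proof.} Take an invariant Radon measure $\mu\neq0$ on $J$. The signed measure $\tau(g)$ of the half-open interval from $x$ to $g(x)$ does not depend on $x\in J$, and $\tau:N\to\R$ is a homomorphism. If $g$ has a fixed point in $J$ then $\tau(g)=0$. If $\tau(g)=0$ then $g$ fixes every point of the support of $\mu$. So $[N,N]$ fixes this support. Since $N$ has no common fixed point in $J$, the homomorphism $\tau$ is nonzero on some element of $T$. $\Box$\medskip

Finally we recall the groups of R. Grigorchuk. Define permutations of $\Z^{\N}$ by $a(x,\xi)=(x+1,\xi)$ and, recursively, by
$$
\begin{array}{llll}
b(x,\xi)=(x,a\xi), & c(x,\xi)=(x,a\xi), & d(x,\xi)=(x,\xi) & \text{for $x$ even,}\\
b(x,\xi)=(x,c\xi), & c(x,\xi)=(x,d\xi), & d(x,\xi)=(x,b\xi) & \text{for $x$ odd.}
\end{array}
$$
They preserve the lexicographic order, so they generate a left-orderable group $\tilde G$. Its growth function $v(R)$ is subexponential (\cite{Gr}, \cite{GM}; see also \cite{N1}).

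Reducing modulo $2$, the group $\tilde G$ acts on $\{0,1\}^{\N}$ through the first Grigorchuk group $G$. In $G$ the four generators are involutions and $\{1,b,c,d\}$ is a subgroup. The orbit $X$ of $\rho=1^\infty$ is the set of sequences with finitely many zeros.

\begin{defn}
The \textit{inverted orbit} of a word $s_1\cdots s_l$ in $a^{\pm1},b^{\pm1},c^{\pm1},d^{\pm1}$ is the set $\{\rho,\ s_1\rho,\ s_1s_2\rho,\dots,\ s_1\cdots s_l\rho\}\subset X$.
\end{defn}

\begin{thm}[\cite{BE1}, Proposition 4.4 and Lemma 4.9]\label{inverted}
There are $C>0$ and $\beta<1$ such that, for every $R\geq1$, the words of length at most $R$ have at most $e^{CR^\beta}$ distinct inverted orbits, each with at most $CR^\beta$ points.
\end{thm}

\section{Proof of Theorem \ref{MT1}}

For a finitely generated group $A=\langle u_1,\dots,u_k\rangle$ we put
$$W(A)=\Big(\bigoplus_{x\in X}A\Big)\rtimes\tilde G,$$
and we write $u[x]$ for the copy of $u\in A$ at the site $x\in X$. The proof relies on three things:
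\begin{itemize}
\item[i)] generating sets of $W(A)$ whose growth rates tend to zero;
\item[ii)] the subexponential growth of $W(A)$ when $A$ is nilpotent;
\item[iii)] a construction of $C^1$ actions from left-orderable quotients of subexponential growth.
\end{itemize}

\subsection{Three Lemmas}
The idea of the first lemma, to place the generators of $A$ at distant sites, is due to Bartholdi and Erschler \cite{BE2}.

\begin{LA}
For every finitely generated group $A$ we have $\Entalg(W(A))=0$.
\end{LA}

\textbf{Proof.} Let $x_m=1^m01^\infty\in X$. Since $\tilde G$ is transitive on $X$, for each $n$ the set
$$S_n=\{a,\,b,\,c,\,d,\ u_1[x_{n+2}],\ u_2[x_{n+4}],\dots,\ u_k[x_{n+2k}]\}$$
generates $W(A)$.

Along $\rho$, the sections of the generators of $G$ at positive depth belong to $\{1,b,c,d\}$. Along any other ray they are eventually trivial. Hence, for each $g\in G$ and all large $m$, there is $\sigma\in\{1,b,c,d\}$ such that $g(1^m\xi)=g(1^m)\,\sigma(\xi)$ for all $\xi$. Writing $\pi_m(y)$ for the first $m$ letters of $y$, we get
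\begin{equation}\label{sites}
g\,x_m\in\{\pi_m(g\rho)\,01^\infty,\ \pi_m(g\rho)\,001^\infty\}.
\end{equation}

Fix $R$. Choose $n$ so that (\ref{sites}) holds for all $m\geq n$ and all $g$ of length at most $R$. A word of length at most $R$ in $S_n^{\pm1}$ is equal to a product of at most $R$ factors $u_i^{\pm1}[g\,x_{n+2i}]$, followed by an element of $\tilde G$ of length at most $R$. Here each $g$ is a prefix of the word obtained by keeping only the letters from $\tilde G$. So $g\rho$ belongs to the inverted orbit $O$ of that word.

By (\ref{sites}), the sites which occur lie in a set of at most $2k\,\#O$ points determined by $O$. The last zero of $g\,x_{n+2i}$ is in position $n+2i+1$ or $n+2i+2$, so a site determines the index $i$. Thus each site carries a power of one prescribed generator $u_i$, with exponent in $[-R,R]$. Theorem \ref{inverted} gives
$$\#B_{S_n}(R)\leq v(R)\cdot e^{CR^\beta}\cdot(2R+1)^{2kCR^\beta}.$$
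The right-hand side is subexponential in $R$ and independent of $n$. The lemma follows from fact (1). $\Box$

\begin{LB}
If $A$ is left-orderable, so is $W(A)$. If $A$ is nilpotent, $W(A)$ has subexponential growth.
\end{LB}

\textbf{Proof.} Left-orderability is preserved by direct sums and by extensions. For the second claim, use the generators $a,b,c,d,u_1[\rho],\dots,u_k[\rho]$. The sites occurring in a word then lie in its inverted orbit. So the ball of radius $R$ has at most
$$v(R)\cdot e^{CR^\beta}\cdot v_A(R)^{CR^\beta}$$
elements, where the growth function $v_A$ of $A$ is bounded by a polynomial. $\Box$\medskip

Lemmas A and B prove the Embedding Theorem. The next lemma is a version of the smoothing constructions of \cite{FF}, \cite{N1} and \cite{KMST}; we include the proof.

\begin{LC}
Let $W$ be a finitely generated group, and let $W\to W_j$, $j\geq1$, be epimorphisms whose kernels have trivial intersection. Assume that each $W_j$ is left-orderable and has subexponential growth. Then $W$ embeds in $\Diff^1_+([0,1])$ as a group without crossings.
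\end{LC}

\textbf{Proof.} Fix a finite generating set of $W$, and let $|\cdot|$ denote the resulting word length on $W$ and on each $W_j$. The series $P_j(s)=\sum_{\omega\in W_j}e^{-s|\omega|}$ converges for all $s>0$. Order $\Omega=\bigsqcup_jW_j$ first by the index $j$ and then by a left order on $W_j$. The group $W$ acts faithfully on $\Omega$ and preserves this order.

For $\omega\in W_j$ put
$$\lambda(\omega)=\sum_{m\geq j}2^{-m-1}\,\frac{e^{-|\omega|/m}}{P_j(1/m)}.$$
The total weight of $W_j$ is $2^{-j}$, so that of $\Omega$ is $1$. Let $\gamma\in W$. Replacing $\omega$ by $\gamma\omega$ changes the logarithm of the $m$-th term by at most $|\gamma|/m$. Hence $|\log(\lambda(\gamma\omega)/\lambda(\omega))|\leq|\gamma|/j$ on $W_j$. Moreover, for fixed $j\leq M$, the terms with $m<M$ become negligible compared with the $M$-th term as $|\omega|\to\infty$. Therefore
\begin{equation}\label{ratio}
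\lambda(\gamma\omega)/\lambda(\omega)\longrightarrow1\quad\text{as $\omega$ leaves every finite subset of $\Omega$.}
\end{equation}

Let $p_\omega=\sum_{\omega'<\omega}\lambda(\omega')$ and $I_\omega=(p_\omega,\,p_\omega+\lambda(\omega))$. These intervals are disjoint, are ordered as $\Omega$, and have total length $1$. Define a diffeomorphism $\varphi_\omega:\R\to I_\omega$ by
$$\varphi_\omega(y)=p_\omega+\frac{\lambda(\omega)}2+\frac{\lambda(\omega)}\pi\arctan\big(\lambda(\omega)\,y\big).$$
With $\lambda=\lambda(\omega)$ and $\lambda'=\lambda(\gamma\omega)$, the derivative of $\varphi_{\gamma\omega}\circ\varphi_\omega^{-1}$ at $\varphi_\omega(y)$ is
$$\frac{\lambda'^2\,(1+\lambda^2y^2)}{\lambda^2\,(1+\lambda'^2y^2)}.$$
It lies between $1$ and $(\lambda'/\lambda)^2$, and it tends to $1$ at both ends of $I_\omega$.

Let $D_\gamma$ be equal to this derivative on each $I_\omega$, and to $1$ elsewhere. By (\ref{ratio}), $D_\gamma-1$ is a uniformly convergent sum of continuous functions, so $D_\gamma$ is continuous and positive. Put $f_\gamma(x)=\int_0^xD_\gamma$. As the intervals $I_\omega$ have full measure, $f_\gamma(1)=1$ and
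$$f_\gamma(p_\omega)=\sum_{\omega'<\omega}\lambda(\gamma\omega')=p_{\gamma\omega}.$$
Thus $f_\gamma\in\Diff^1_+([0,1])$, and $f_\gamma=\varphi_{\gamma\omega}\circ\varphi_\omega^{-1}$ on $I_\omega$. By density $\gamma\mapsto f_\gamma$ is a homomorphism. It is injective because $W$ acts faithfully on $\Omega$.

Each interval $[1-2^{1-j},\,1-2^{-j}]$ is invariant, and $W$ acts on it through $W_j$. A crossing would lie in one of these intervals and would give a free subsemigroup of rank two in $W_j$. This is impossible. $\Box$

\subsection{End of the proof}
Let $\mathbb F_2$ be the free group of rank two and let $W=W(\mathbb F_2)$. This group is generated by six elements and contains $\mathbb F_2$. Its algebraic entropy is zero by Lemma A.

Let $A_j$ be the free nilpotent group of rank two and class $j$. It is torsion-free and nilpotent, hence left-orderable. By Magnus' theorem, the kernels of the maps $\mathbb F_2\to A_j$ have trivial intersection, and so do the kernels of the maps $W\to W(A_j)$. Lemma B shows that Lemma C applies. This proves Theorem \ref{MT1}. $\Box$

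\section{Proof of Theorem \ref{MT2} and Applications}

\subsection{Proof of the Finite Generation Theorem}
We need short elements in the derived subgroups, with a bound on their length that does not depend on the generating set. The following lemma is proved in the Appendix.

\begin{lem}\label{short}
Let $Q$ be a finitely generated virtually nilpotent group and let $j\geq0$. There is an integer $r$ such that, for every finite generating set $S$ of $Q$, the set $B_S(r)\cap Q^{(j)}$ generates a subgroup of finite index in $Q^{(j)}$.
\end{lem}

Let $\Entalg(\Gamma)=0$. We argue by induction on $j$. Suppose that $N=\Gamma^{(j)}$ is finitely generated and that $[N,N]$ is not. Theorem \ref{bns} gives a homomorphism $\chi$ and an action of $N$ on an $\R$-tree with a fixed end $e$. We shall find an invariant line.

The quotient $Q=\Gamma/[N,N]$ is solvable and has zero algebraic entropy, so it is virtually nilpotent by Theorem \ref{osin}. Let $r$ be given by Lemma \ref{short}, and choose a generating set $S$ of $\Gamma$ with
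\begin{equation}\label{small}
\Ent(\Gamma,S)<\frac{\log2}{r+2}.
\end{equation}
For $\gamma\in\Gamma$ and $l\geq1$, let $\mathcal H(\gamma,l)$ be the set of hyperbolic elements in $\gamma\,(B_S(l)\cap N)\,\gamma^{-1}$.\medskip

\textit{The set $\mathcal H(\gamma,r)$ is not empty.} The homomorphism $n\mapsto\chi(\gamma n\gamma^{-1})$ is nonzero on $N/[N,N]=Q^{(j)}$. It cannot vanish on a subgroup of finite index, so it is nonzero on some element of $B_S(r)\cap N$.\medskip

\textit{All the elements of $\mathcal H(\gamma,r+2)$ have the same axis.} This is the usual ping-pong on a tree, as in \cite{BH}. Suppose that two of them, $g$ and $h$, have different axes. These axes meet in a ray $[p,e)$ and branch at $p$. Replacing $g$ and $h$ by their inverses if necessary, we may assume that both translate away from $e$. Let $D$ be the set of points $x$ with $p\in[x,e)$. Then $gD$ and $hD$ are disjoint subsets of $D\setminus\{p\}$, so $g$ and $h$ freely generate a free semigroup. The same holds for $\gamma^{-1}g\gamma$ and $\gamma^{-1}h\gamma$, which lie in $B_S(r+2)$. By fact (3) this contradicts (\ref{small}).\medskip

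Call this common axis $L_\gamma$. We finish with a connectedness argument, of the kind used for Margulis lemmas (compare \cite{Ce}, \S3). For $s\in S^{\pm1}$ we have
$$\varnothing\neq\mathcal H(\gamma s,r)\subset\mathcal H(\gamma,r+2),$$
so $L_{\gamma s}=L_\gamma$. The Cayley graph of $\Gamma$ is connected, hence $L_\gamma=L_1$ for all $\gamma$. On the other hand $L_n=nL_1$ for $n\in N$. Thus $L_1$ is an $N$-invariant line, contradicting Theorem \ref{bns}. $\Box$

\subsection{Proof of Theorem \ref{MT2}}
We may assume that $\alpha\leq1$. Let $\Gamma$ be a finitely generated subgroup of $\Diff_+^{1+\alpha}([0,1])$ without crossings, with $\Entalg(\Gamma)=0$. Fix an integer $k>1/\alpha$. We shall prove that $\Gamma^{(k+1)}$ is trivial. Theorem \ref{osin} will then show that $\Gamma$ is virtually nilpotent.

By the Finite Generation Theorem, each $\Gamma^{(j)}$ has a finite generating set $T_j$. Let $\mathcal C_j$ be the set of components of $\supp\Gamma^{(j)}$. The group $\Gamma$ permutes $\mathcal C_j$, and $\Gamma^{(j)}$ preserves each member of $\mathcal C_j$. Lemma \ref{conrad} has two consequences:
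\begin{itemize}
\item[(a)] for each $J\in\mathcal C_j$, some element of $T_j$ has no fixed point in $J$;
\item[(b)] if $J'\in\mathcal C_{j+1}$ lies in $J\in\mathcal C_j$, and $f\in\Gamma^{(j)}$ has no fixed point in $J$, then the intervals $f^nJ'$, $n\in\Z$, are pairwise disjoint.
\end{itemize}
Indeed, in (b) the interval $J'$ has an endpoint inside $J$, and no nonzero power of $f$ fixes that endpoint.

We control distortion along a random sequence of compositions, a method introduced in \cite{DKN}.

\begin{lem}\label{path}
For every $I\in\mathcal C_k$ there is a sequence $s_1,s_2,\dots$ in $T_0\cup\dots\cup T_{k-1}$ such that the elements $\gamma_n=s_n\cdots s_1$ satisfy $\sum_{n\geq0}|\gamma_nI|^\alpha<\infty$.
\end{lem}

\textbf{Proof.} Given $K\in\mathcal C_k$, let $K=K_k\subset\dots\subset K_0$ with $K_j\in\mathcal C_j$. By (a), for each $j<k$ we can choose $f_j=f_j(K)\in T_j$ without fixed points in $K_j$. The interval
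\begin{equation}\label{box}
f_0^{n_0}f_1^{n_1}\cdots f_{k-1}^{n_{k-1}}K
\end{equation}
lies in $f_0^{n_0}K_1$, so by (b) it determines $n_0$. Removing the first factor and repeating, we see that it determines all the exponents.

Define random intervals $J_0=I,\,J_1,\,J_2,\dots$ as follows. The interval $J_i$ is given by (\ref{box}) with $K=J_{i-1}$, where $n_0,\dots,n_{k-1}$ are chosen uniformly in $\{1,\dots,2^i\}$, independently of each other and of the earlier choices. Then
$$\mathbb P(J_i=K)\leq2^{-ik}\qquad\text{for all }K\in\mathcal C_k.$$
We apply the letters of (\ref{box}) one at a time, from right to left. Concatenating the stages $i=1,2,\dots$ defines the sequence $(s_n)$.

Stage $i$ has at most $k2^i$ letters. Let $J_{i,m}$ be the interval to which its $m$-th letter is applied, with $J_{i,m}=\varnothing$ if there is no such letter. There are at most $L=\prod_{j<k}\#T_j$ possible tuples $(f_0,\dots,f_{k-1})$. Once the tuple and the exponents are fixed, $J_{i,m}$ is either empty or the image of $J_{i-1}$ under a fixed element of $\Gamma$. Hence
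$$\mathbb P(J_{i,m}=K)\leq L\,2^{-(i-1)k}\qquad\text{for all }K\in\mathcal C_k.$$
The members of $\mathcal C_k$ have total length at most $1$, so $\mathbb E\,|J_{i,m}|\leq L\,2^{-(i-1)k}$. By Jensen's inequality, and since $k\alpha>1$,
$$\mathbb E\sum_{n\geq0}|\gamma_nI|^\alpha\leq\sum_{i\geq1}k\,2^i\big(L\,2^{-(i-1)k}\big)^\alpha<\infty.$$
So almost every sequence has the required property. $\Box$\medskip

\textbf{End of the proof of Theorem \ref{MT2}.} Suppose that $\Gamma^{(k+1)}$ is not trivial. Choose $I'\in\mathcal C_{k+1}$ and let $I\in\mathcal C_k$ contain it. Take $\gamma_n$ as in Lemma \ref{path}; note that $|\gamma_nI|\to0$. Let $C_1$ be a common $\alpha$-H\"older constant for $s'$ and $\log s'$, where $s\in T_0\cup\dots\cup T_k$. For $x,y\in I$ the chain rule gives
\begin{equation}\label{dist}
\frac{\gamma_n'(x)}{\gamma_n'(y)}\leq\exp\Big(C_1\sum_{m\geq0}|\gamma_mI|^\alpha\Big)=:C_2.
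\end{equation}

By (a), some $h_n\in T_k$ has no fixed point in $\gamma_nI$. It fixes the endpoints of $\gamma_nI$, so its derivative equals $1$ somewhere in this interval. Therefore
$$|h_n(y)-y|\leq C_1|\gamma_nI|^{1+\alpha}\qquad\text{for }y\in\gamma_nI.$$
Put $g_n=\gamma_n^{-1}h_n\gamma_n$. By (\ref{dist}), the derivative of $\gamma_n^{-1}$ on $\gamma_nI$ is at most $C_2|I|/|\gamma_nI|$. Hence
$$\sup_{x\in I}|g_n(x)-x|\leq C_1C_2\,|I|\,|\gamma_nI|^\alpha\longrightarrow0.$$
But $g_n$ belongs to $\Gamma^{(k)}$ and has no fixed point in $I$. By (b) it sends $I'$ to a disjoint interval, so this supremum is at least $|I'|$. This contradiction ends the proof. $\Box$

\subsection{Applications}
Crossings are allowed in the next two statements. The first proof uses the linearization argument of W. Thurston's stability theorem \cite{Th}.

\begin{cor}\label{hyp}
Let $\alpha>0$ and let $\Gamma\subset\Diff_+^{1+\alpha}([0,1])$ be a finitely generated group with no common fixed point in $(0,1)$. Assume that $t'(0)\neq1$ for some $t\in\Gamma$. Then $\Gamma$ is abelian or has uniform exponential growth.
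\end{cor}

\textbf{Proof.} We may assume $\alpha\leq1$ and $\lambda=t'(0)<1$. Suppose that $\Entalg(\Gamma)=0$. Then $N=[\Gamma,\Gamma]$ has finitely many generators $h_1,\dots,h_m$, and $\Gamma/[N,N]$ is virtually nilpotent. So a power of $t$ acts unipotently on $(N/[N,N])\otimes\R$. Denote by $\|g\|$ the word length of the class of $g\in N$ in $N/[N,N]$. There are then constants $C_3$ and $q$ such that $\|t^ph_it^{-p}\|\leq C_3\,p^q$ for all $i$ and all $p\geq1$.

Put $\delta_g(x)=g(x)-x$ and $M(x)=\max_i|\delta_{h_i}(x)|$. Every element of $N$ has derivative $1$ at $0$. So for $g,h\in N$ we have $\delta_{gh}=\delta_g+\delta_h+o(|\delta_h|)$ as $x\to0$. By induction on word length, the map $g\mapsto\delta_g$ is additive up to errors $o(M)$. Hence, for each fixed $g\in N$,
$$|\delta_g(x)|\leq(\|g\|+o(1))\,M(x)\qquad(x\to0).$$
Apply this to $g=t^ph_it^{-p}$ at the point $t^px$. For $x$ small enough, depending on $p$, we obtain
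$$M(x)\leq2C_3\,p^q\,\lambda^{-p}M(t^px).$$
Fix $p$ with $2C_3\,p^q\leq\lambda^{-\alpha p/2}$ and iterate. For small $x$ and all $n$,
$$M(x)\leq\lambda^{-(1+\alpha/2)pn}M(t^{pn}x).$$
Now $M(y)=O(y^{1+\alpha})$, and $(t^nx)^{1/n}\to\lambda$ for small $x>0$. So the right-hand side tends to zero, and $N$ is trivial near $0$.

If $N$ were nontrivial, $\inf\supp N$ would be a point of $(0,1)$ fixed by $\Gamma$. Hence $\Gamma$ is abelian. $\Box$

\begin{cor}\label{pp}
Let $\Gamma$ be a finitely generated group of increasing homeomorphisms of $\R$ which are piecewise projective, with finitely many pieces. Then $\Gamma$ is virtually nilpotent or has uniform exponential growth.
\end{cor}

\textbf{Proof.} Suppose that $\Entalg(\Gamma)=0$, and let $(u,v)$ be a component of $\supp\Gamma$. The right germs of $\Gamma$ at $u$ lie in a point stabilizer of $\mathrm{PSL}_2(\R)$, which is metabelian. As $\Gamma^{(2)}$ is finitely generated, it is trivial on a right neighbourhood of $u$. If it were nontrivial on $(u,v)$, the infimum of its support in $(u,v)$ would be an interior point fixed by $\Gamma$. Hence $\Gamma^{(2)}$ is trivial, and Theorem \ref{osin} applies. $\Box$

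\begin{rmk}
Corollary \ref{pp} applies to all finitely generated subgroups of Thompson's group $F$. For $F$ itself it recovers the result of \cite{dlH}.
\end{rmk}

\section{Examples and Counterexamples}

\begin{exmp}[An amenable example]
In \S3.2 the free group can be replaced by any finitely generated, residually torsion-free nilpotent group $A$ of exponential growth. Take $A=\Z\wr\Z$, with the quotients $A_j=(\Z[t^{\pm1}]/(t-1)^j)\rtimes\Z$. Then $W(A)$ is an amenable subgroup of $\Diff_+^1([0,1])$ of non-uniform exponential growth.
\end{exmp}

\begin{exmp}[Nilpotent groups]
In Theorem \ref{MT2}, ``virtually nilpotent'' cannot be replaced by ``virtually abelian''. The integral Heisenberg group embeds in $\Diff_+^{1+\alpha}([0,1])$ for every $\alpha<1$ (\cite{CJN}), and it has no crossings since its growth is polynomial.
\end{exmp}

\begin{exmp}[Other normal subgroups]
The group $W$ of Theorem \ref{MT1} is not solvable, and all its derived subgroups are finitely generated. Its normal subgroup $\bigoplus_X\mathbb F_2$ is not finitely generated, although the quotient $\tilde G$ has subexponential growth. So the Finite Generation Theorem does not extend to the kernels of all such quotients.
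\end{exmp}

\begin{rmk}
Let $\Gamma\subset\Diff_+^{1+\alpha}([0,1])$ be a group of non-uniform exponential growth with no common fixed point in $(0,1)$. By Theorem \ref{MT2} and Corollary \ref{hyp}, it must have a crossing, and all its elements must be tangent to the identity at both endpoints. We leave open whether such a group exists. Our arguments also give no information on perfect groups acting on the circle, so they do not answer the question of \cite{SS} on Thompson's group $T$.
\end{rmk}

\section*{Appendix}

\textbf{Proof of Lemma \ref{short}.} The group $Q$ has a torsion-free nilpotent normal subgroup of finite index, which embeds in a group of unitriangular integer matrices. Inducing this representation, we regard $Q$ as a subgroup of some $\GL_n(\Z)$ with a unipotent subgroup of finite index. Let $\mathbf Q$ be its Zariski closure in $\GL_n(\C)$. Its identity component $\mathbf Q^0$ is unipotent.

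Every closed subgroup of $\mathbf Q^0$ is connected. So a strict inclusion between closed subgroups of $\mathbf Q$ increases either the dimension or the image in $\mathbf Q/\mathbf Q^0$. An increasing chain of closed subgroups therefore has at most
$$\ell=\dim\mathbf Q+\#(\mathbf Q/\mathbf Q^0)$$
strict inclusions.

Put $r_0=1$ and $r_{j+1}=4r_j+2\ell$. Let $S$ generate $Q$. We claim that $T=B_S(r_j)\cap Q^{(j)}$ generates a Zariski dense subgroup of $Q^{(j)}$. This is clear for $j=0$. Assume it for $j$, and let $\mathbf C_m$ be the Zariski closure of the group generated by
$$\gamma\,[x,y]\,\gamma^{-1},\qquad x,y\in T,\quad\gamma\in B_S(m).$$
We have $\mathbf C_m=\mathbf C_{m+1}$ for some $m\leq\ell$. This group is then normalized by $S^{\pm1}$, hence by $\mathbf Q$. The elements of $T$ commute in $\mathbf Q/\mathbf C_m$. By density the image of $Q^{(j)}$ in this quotient is abelian, so $Q^{(j+1)}\subset\mathbf C_m$. The elements used to define $\mathbf C_m$ belong to $B_S(r_{j+1})\cap Q^{(j+1)}$, which proves the claim for $j+1$.

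Finally, by Malcev's theory, the Hirsch length of a virtually unipotent subgroup of $\GL_n(\Z)$ equals the dimension of its Zariski closure. A Zariski dense subgroup of $Q^{(j)}$ thus has the same Hirsch length as $Q^{(j)}$, and so has finite index. We take $r=r_j$. $\Box$

\end{document}
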